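\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\bR{\mathbb R}
\def\cA{\mathcal A}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\tB{\widetilde B}

\begin{document}

\title[Determining forms with $G^{2/3}$ parameters]{Determining forms for the 2D Navier-Stokes equations with $G^{2/3}$ parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a determining form for the periodic 2D Navier-Stokes equations that is globally Lipschitz on the whole space $C_b(\bR;\bR^N)$. Its steady states are the observed trajectories of the global attractor, and a globally Lipschitz map recovers the velocity from them. If $G$ is the Grashof number, then $N=O(G)$ modes, nodes or volume elements suffice. Almost every choice of $O(G^{2/3})$ linear combinations of these also suffices, as does almost every set of $O(G^{2/3})$ nodes when the force is analytic. The proof rests on a new trace inequality, which also shows that the attractor has dimension $O(G^{2/3})$. This removes the logarithm from the bound of Constantin, Foias and Temam and matches the lower bound of Liu.
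\end{abstract}
\maketitle

\section{Introduction}

The long time behavior of the periodic 2D Navier-Stokes equations (NSE) is carried by a compact global attractor $\cA$. In terms of the Grashof number $G$, Constantin, Foias and Temam \cite{CFT} proved that
\begin{equation}\label{CFT}
\dim\cA\le cG^{2/3}(1+\log G)^{1/3},
\end{equation}
and Liu \cite{Liu} found forces, with $G$ arbitrarily large, for which $\dim\cA\ge c'G^{2/3}$. To our knowledge the logarithmic gap has remained open; see \cite{IZ,KISZ} for recent accounts. It is also not known whether an inertial manifold reduces the dynamics to a finite system of Lipschitz ordinary differential equations (ODEs).

A trajectory in $\cA$ is nevertheless determined by the history of finitely many modes, nodes or volume elements, and Jones and Titi \cite{JT} showed that $O(G)$ of them are enough. Foias, Jolly, Kravchenko and Titi \cite{FJKT1,FJKT2} used such parameters to build ODEs in spaces of trajectories, called \emph{determining forms}. The form in \cite{FJKT2} is defined for a general interpolant $J$, on a ball of $C^1_b(\bR;\bR^N)$. Its steady states are the functions $Ju$, where $u$ is a trajectory in $\cA$, and its main ingredient is a Lipschitz \emph{lifting map} $W$ with $W(Ju)=u$. The hypotheses there require $N\gtrsim G^{14}\log G$. The dynamics of this form was described completely in \cite{FJLT}. Biswas, Foias, Mondaini and Titi \cite{BFMT} constructed $W$ on a ball of radius $\rho$ in a space of merely continuous trajectories, under a condition that amounts to $N\gtrsim\rho^2\log\rho$. For the natural radius $\rho\sim G$ this is $G^2\log G$.

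We improve the main theorem of \cite{FJKT2} in two steps. First, for all the interpolants considered there, we lower the requirement to $N\gtrsim G$, the Jones--Titi threshold. The lifting map and the determining form become globally Lipschitz on all of $C_b(\bR;\bR^N)$, and the force need only be square integrable. Second, we go below that threshold: for almost every choice of linear measurements, $N\gtrsim G^{2/3}$ is enough. For this we estimate the dimension of a set which contains $\cA\times\cA$ together with the directions along which two trajectories separate. A by-product is the optimal bound
\[
\dim\cA\le cG^{2/3}.
\]

It is known that generic linear maps \cite{SYC,HK}, and generic nodes \cite{FR}, parametrize $\cA$ once their number exceeds a multiple of $\dim\cA$. We use the counting arguments of these papers. The inverse maps obtained there are continuous or H\"older continuous, and for general parabolic equations they cannot be made Lipschitz \cite{EKZ}. Here we obtain a Lipschitz inverse by letting it depend on the past of the measurements, with exponentially fading memory. Kalantarov, Kostianko and Zelik \cite{KKZ} showed that one generic polynomial functional is determining for a parabolic equation with finitely many equilibria, again with continuous reconstruction. We use more functionals, but they are linear, the reconstruction is Lipschitz, and nothing is assumed about the equilibria. The exponent $2/3$ is optimal for the dimension of $\cA$; we do not claim that it is optimal for the number of parameters in a determining form.

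Section \ref{setting} contains background material and the trace inequality. Section \ref{results} defines the determining form and states the results. The three theorems on which it depends are proved in sections \ref{pfdim}, \ref{pflift} and \ref{pfstab}.

\section{Functional setting and a trace inequality}\label{setting}

Let $\nu$ be the viscosity and $2\pi/\kappa_0$ the period. We rescale so that $\nu=\kappa_0=1$ and $\Omega=(\bR/2\pi\mathbb Z)^2$; this does not change $G=|f|/(\nu\kappa_0)^2$. Let $H$ be the space of divergence-free, mean-zero fields in $L^2(\Omega)^2$, with inner product $(\cdot,\cdot)$ and norm $|\cdot|$. The Euclidean norm is also written $|\cdot|$. Let $A=-\Delta$ be the Stokes operator and $V=D(A^{1/2})$, with norm $\|\phi\|=|A^{1/2}\phi|$. With $\mathcal P$ the Leray projector, put
\[
B(\phi,\psi)=\mathcal P((\phi\cdot\nabla)\psi),\qquad \tB(\phi,\psi)=B(\phi,\psi)+B(\psi,\phi).
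\]
The NSE read
\begin{equation}\label{NSE}
\frac{du}{ds}+Au+B(u,u)=f .
\end{equation}
Throughout, $f\in H$, $G=|f|\ge1$, and
\[
\sigma=G^{2/3},\qquad d=10^3G^{2/3}.
\]
We have not tried to optimize numerical constants. The letter $c$ denotes absolute constants, while $C$ may depend on $f$ and on parameters that have been fixed. We write $\dim$ for the upper box-counting dimension.

The following facts are standard \cite{CF,T}. For $\phi,\psi\in D(A)$,
\begin{gather}
(B(\phi,\phi),A\phi)=0,\qquad (\tB(\psi,\phi),A\phi)=-(B(\phi,\phi),A\psi),\label{ortho}\\
\|\phi\|_\infty\le c_A|\phi|^{1/2}|A\phi|^{1/2},\qquad |\tB(\phi,\psi)|\le c|A\phi|\,\|\psi\|,\label{agmon}
\end{gather}
where we take $c_A\ge1$. Let $S(s)$ be the solution semigroup, and let $\cK$ be the set of solutions of \eqref{NSE} on $\bR$ that are bounded in $V$. The attractor $\cA=\{u(0):u\in\cK\}$ is compact in $V$, invariant, and contains a steady state $u^*$. Moreover $\cK\subset C_b(\bR;D(A))$.

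For a function $w$ on $\bR$ with values in $H$ or $\bR^N$, set
\[
[w]=\sup_{s\in\bR}\Big(\int_s^{s+1}|w|^2\Big)^{1/2}.
\]
Let $Y=\{w\in C_b(\bR;V):[Aw]<\infty\}$, with $\|w\|_Y=\max\{\sup_s\|w(s)\|,[Aw]\}$. The enstrophy inequality $\frac d{ds}\|u\|^2+|Au|^2\le G^2$ gives
\begin{equation}\label{apriori}
\|u\|_Y\le\sqrt2\,G\qquad\text{for all }u\in\cK .
\end{equation}

The space $H$ has an orthonormal basis $e_1,e_2,\dots$ with $Ae_k=\lambda_ke_k$ and $1=\lambda_1\le\lambda_2\le\cdots$. It consists of one field $(\sqrt2\pi|j|)^{-1}j^\perp\cos(j\cdot x)$ or $(\sqrt2\pi|j|)^{-1}j^\perp\sin(j\cdot x)$ for each $j\in\mathbb Z^2\setminus\{0\}$. Counting lattice points in a square gives $k\le(2\lambda_k^{1/2}+1)^2-1\le8\lambda_k$. Thus
\begin{equation}\label{eig}
\|e_k\|_\infty\le\tfrac14,\qquad\lambda_k\ge k/8 .
\end{equation}

\begin{lemma}\label{trace}
Let $\psi_1,\dots,\psi_n\in D(A)$ be orthonormal in $V$, and let $T=\sum_j|A\psi_j|^2$. Then $T\ge n^2/16$ and
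\begin{equation}\label{traceineq}
\Big|\sum_{j=1}^nB(\psi_j,\psi_j)\Big|\le4T^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
By the variational principle $T\ge\lambda_1+\dots+\lambda_n$, so $T\ge1$ and $T\ge n^2/16$. Expand the first argument of $B$ in the basis $e_k$. The expansion converges in $D(A)$, so
\[
\sum_jB(\psi_j,\psi_j)=\sum_kB(e_k,\eta_k),\qquad\eta_k=\sum_j(\psi_j,e_k)\psi_j .
\]
Put $\beta_k=\|\eta_k\|$. By orthonormality, $\beta_k^2=\sum_j(\psi_j,e_k)^2$. The $V$-inner product of $\psi_j$ and $e_k$ is $\lambda_k(\psi_j,e_k)$, and $\|e_k\|^2=\lambda_k$. Hence Bessel's inequality in $V$ and Parseval's identity in $H$ give, respectively,
\[
\beta_k\le\lambda_k^{-1/2},\qquad\sum_k\lambda_k^2\beta_k^2=T .
\]
Let $m=\lceil T^{1/2}\rceil$, so that $T^{1/2}\le m\le2T^{1/2}$. By \eqref{eig},
\[
\sum_k\beta_k\le\sum_{k\le m}\lambda_k^{-1/2}+T^{1/2}\Big(\sum_{k>m}\lambda_k^{-2}\Big)^{1/2}\le\sqrt{32m}+8\sqrt{T/m}\le16T^{1/4}.
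\]
Since $|B(e_k,\eta_k)|\le\|e_k\|_\infty\|\eta_k\|\le\beta_k/4$, the lemma follows.
\end{proof}

The logarithm in \eqref{CFT} comes from applying the Cauchy-Schwarz inequality in $j$ at each point of $\Omega$, and then estimating $\|\sum_j|\psi_j|^2\|_\infty$. That quantity can be of order $\log n$. The proof above avoids it by summing over $j$ before taking any absolute value.

\section{The determining form and the main results}\label{results}

\subsection{Interpolant operators}
We consider bounded linear maps $J:D(A)\to\bR^N$. A finite rank interpolant is viewed as such a map by identifying its range, with the $L^2$ norm, with $\bR^N$. Define $h>0$ by
\[
h^{-2}=12c_AG .
\]
We call $J$ \emph{admissible} if
\begin{equation}\label{adm}
|\phi|\le2|J\phi|+h^2|A\phi|\qquad\text{for all }\phi\in D(A).
\end{equation}
The interpolants of \cite{AOT,FJKT2}, with mesh size $\ell$, satisfy
\[
|J\phi-\phi|\le c_1\ell\|\phi\|+c_2\ell^2|A\phi| .
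\]
Because $c_1\ell\|\phi\|\le\frac12|\phi|+\frac12c_1^2\ell^2|A\phi|$, they are admissible whenever $(c_1^2+2c_2)\ell^2\le h^2$. For modes, nodes and volume elements the rank is $O(\ell^{-2})$, so it can be taken to be $O(G)$. In particular, the projection $P_m\phi=((\phi,e_k))_{k\le m}$ is admissible if $\lambda_{m+1}\ge h^{-2}$. The second approximation property assumed in \cite{FJKT2}, for $\nabla J$, will not be needed.

\subsection{Determining form}
We begin with the size of the attractor.

\begin{theorem}\label{thdim}
The attractor satisfies $\dim\cA\le10^3G^{2/3}$, in $V$ and hence in $H$.
\end{theorem}

The phase space of the determining form is $X=C_b(\bR;\bR^N)$, with the supremum norm. A \emph{lifting map} for $J$ is a bounded, globally Lipschitz map $W:X\to Y$ such that $W(Ju)=u$ for every $u\in\cK$.

\begin{theorem}\label{thlift}
Every admissible $J$ has a lifting map, with Lipschitz constant at most $e^{cG}$.
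\end{theorem}

This map is obtained by solving the feedback equation \eqref{nudge} below. To work with fewer parameters we need a stability estimate. For $v\in X$ let
\[
|v|_\sigma=\sup_{s\le0}e^{\sigma s}|v(s)| .
\]

\begin{theorem}\label{thstab}
Consider the following two families of operators.
\begin{enumerate}
\item[(I)] $J=MJ_0$, where $J_0:D(A)\to\bR^{N_0}$ is a fixed admissible operator, $N>d$, and $M$ is an $N\times N_0$ matrix.
\item[(II)] $J\phi=(\phi(\xi_1),\dots,\phi(\xi_n))\in\bR^{2n}$, where $n>d$ and $\xi_i\in\Omega$. In this case $f$ is assumed to be real analytic.
\end{enumerate}
For Lebesgue almost every $M$, respectively almost every $(\xi_1,\dots,\xi_n)$, there is a constant $L$ such that
\begin{equation}\label{stab}
\|u(0)-\tilde u(0)\|\le L\,|Ju-J\tilde u|_\sigma\qquad\text{for all }u,\tilde u\in\cK .
\end{equation}
\end{theorem}

\begin{corollary}\label{corlift}
Every $J$ that satisfies \eqref{stab} has a lifting map.
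\end{corollary}

\begin{proof}
Fix $m$ such that $P_m$ is admissible, and let $W_0$ be its lifting map. Following McShane \cite{McS}, define for $v\in X$ and $k\le m$
\[
\Theta_k(v)=\inf_{u\in\cK}\big\{(u(0),e_k)+L|v-Ju|_\sigma\big\}.
\]
This is finite and $L$-Lipschitz with respect to $|\cdot|_\sigma$. By \eqref{stab}, $\Theta_k(Ju)=(u(0),e_k)$ for $u\in\cK$. Put $\Psi(v)(s)=(\Theta_k(v(s+\cdot)))_{k\le m}$. Since $v$ is bounded and continuous and $\sigma>0$, the map $s\mapsto v(s+\cdot)$ is bounded and continuous with respect to $|\cdot|_\sigma$. So $\Psi$ is a Lipschitz map from $X$ to $C_b(\bR;\bR^m)$. As $\cK$ is invariant under time shifts, $\Psi(Ju)=P_mu$ for $u\in\cK$. Take $W=W_0\circ\Psi$.
\end{proof}

Unlike the map in Theorem \ref{thlift}, this lifting map involves an infimum over $\cK$. Also, the constant $L$ will be obtained by compactness and is not explicit, and the exceptional null sets may depend on $f$.

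Given a lifting map $W$, define
\begin{gather*}
\operatorname{Res}(w)=\sup_{s\in\bR,\ 0\le r\le1}\Big|w(s+r)-w(s)+\int_s^{s+r}\big(Aw+B(w,w)-f\big)\Big|,\\
g(v)=[v-JW(v)]+\operatorname{Res}(W(v)).
\end{gather*}
Our determining form is the following variant of the one in \cite{FJKT2}:
\begin{equation}\label{form}
\frac{dv}{dt}=F(v)=-g(v)\,\frac{v-Ju^*}{\|v-Ju^*\|_X},\qquad F(Ju^*)=0 .
\end{equation}

\begin{theorem}\label{main}
Let $f\in H$ and $G\ge1$. Let $J$ be any admissible operator, or an operator from family {\rm(I)} or {\rm(II)} outside the null set of Theorem \ref{thstab}. In the last two cases one may take $N=O(G^{2/3})$. Then $J$ has a lifting map $W$, and:
\begin{enumerate}
\item[(i)] $F:X\to X$ is globally Lipschitz, so \eqref{form} has a unique global solution for every initial datum in $X$.
\item[(ii)] Every ball of $X$ centered at $Ju^*$ is forward invariant.
\item[(iii)] Every solution converges in $X$, as $t\to\infty$, to a single steady state.
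\item[(iv)] The steady states of \eqref{form} are exactly the functions $Ju$ with $u\in\cK$. The Lipschitz map $W$ sends them bijectively onto $\cK$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $W$ is provided by Theorem \ref{thlift} or Corollary \ref{corlift}. We have $B(w_1,w_1)-B(w_2,w_2)=\frac12\tB(w_1+w_2,w_1-w_2)$, so by \eqref{agmon} the functional $\operatorname{Res}$ is Lipschitz on bounded subsets of $Y$. Also $[Jw]\le C\|w\|_Y$. Hence $g$ is globally Lipschitz, say with constant $L_g$.

If $g(v)=0$, then $W(v)$ solves \eqref{NSE} and is bounded in $V$. So $W(v)\in\cK$ and $v=JW(v)$. Conversely, $g(Ju)=0$ for $u\in\cK$, because $W(Ju)=u$. Since $\|F(v)\|_X=g(v)$, this proves (iv).

Let $p_i=v_i-Ju^*\ne0$ for $i=1,2$. As $g(v_2)\le L_g\|p_2\|_X$,
\[
\|F(v_1)-F(v_2)\|_X\le|g(v_1)-g(v_2)|+g(v_2)\frac{2\|p_1-p_2\|_X}{\|p_2\|_X}\le3L_g\|v_1-v_2\|_X .
\]
The case where some $p_i=0$ is immediate, and (i) follows.

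As in \cite{FJLT}, the motion takes place on rays. If $v(0)=Ju^*+r_0p$ with $\|p\|_X=1$ and $r_0\ge0$, then $v(t)=Ju^*+r(t)p$, where $dr/dt=-g(Ju^*+rp)$. The right side is Lipschitz, nonpositive, and zero at $r=0$. So $r(t)$ is nonincreasing and converges to the largest zero in $[0,r_0]$. This gives (ii) and (iii).
\end{proof}

\section{Proof of Theorem \ref{thdim}}\label{pfdim}

We prove a stronger statement, Proposition \ref{dimZ}, which is needed for Theorem \ref{thstab}. The passage from volume contraction to dimension follows the classical scheme of \cite{DO,CFT,T}.

\subsection{The equation for differences}
For $a,b\in\cA$ let $\bar u(s)=\frac12(S(s)a+S(s)b)$, and consider
\begin{equation}\label{lin}
\frac{dz}{ds}+Az+\tB(\bar u,z)=0,\qquad z(0)=\zeta\in V .
\end{equation}
For $x=(a,b,\zeta)$, denote the solution on $[0,1]$ by $z_x$, and put $\Lambda(a,b)\zeta=z_x(1)$. The difference $S(s)a-S(s)b$ solves \eqref{lin} exactly. Therefore
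\begin{equation}\label{secant}
S(1)a-S(1)b=\Lambda(a,b)(a-b).
\end{equation}

If a term $q$ is added to the right side of \eqref{lin}, then \eqref{agmon} gives
\[
\frac d{ds}\|z\|^2+|Az|^2\le c|A\bar u|^2\|z\|^2+2|q|^2 .
\]
By \eqref{apriori} and Gronwall's inequality,
\begin{equation}\label{linest}
\|z\|_*:=\max_{0\le s\le1}\|z(s)\|+\Big(\int_0^1|Az|^2\Big)^{1/2}\le C\big(\|\zeta\|+\|q\|_{L^2(0,1;H)}\big).
\end{equation}
In particular $\bar u\in C([0,1];V)$ is a Lipschitz function of $(a,b)$. Let $x_0=(a_0,b_0,\zeta_0)$, with corresponding $\bar u_0$. Then $z_x-z_{x_0}$ solves the equation with $q=\tB(\bar u_0-\bar u,z_{x_0})$, and $|q|\le c\|\bar u_0-\bar u\|\,|Az_{x_0}|$. Hence there is a constant $C_*\ge1$ with
\begin{equation}\label{lipz}
\|z_x-z_{x_0}\|_*\le C_*\big(\|\zeta-\zeta_0\|+\|\zeta_0\|\max\{\|a-a_0\|,\|b-b_0\|\}\big).
\end{equation}
So $\Lambda(a,b)$ is Lipschitz in $(a,b)$ for the operator norm on $V$.

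Each $\Lambda(a,b)$ is compact. Indeed, a bounded sequence of initial data gives solutions bounded in $L^2(0,1;D(A))\cap H^1(0,1;H)$. By Aubin's theorem a subsequence converges in $V$ at some time in $(0,1)$, and then at time $1$ by the estimate \eqref{linest} started from that time.

\subsection{Contraction of volumes}

\begin{lemma}\label{cover}
There is an integer $\cN\le e^{304\sigma^2}$ such that, for all $a,b\in\cA$, the image of the unit ball of $V$ under $e^\sigma\Lambda(a,b)$ can be covered by $\cN$ balls of radius $e^{-\sigma}/10$.
\end{lemma}

\begin{proof}
Let $\alpha_1\ge\alpha_2\ge\cdots$ be the singular values of $\Lambda(a,b)$. Take $n$ solutions of \eqref{lin}, and let $\omega(s)$ be the volume in $V$ of the parallelepiped they span. While $\omega>0$, let $\psi_1,\dots,\psi_n$ be a $V$-orthonormal basis of their span at time $s$, and let $T=\sum_j|A\psi_j|^2$. By Liouville's formula \cite[Chapter V]{T}, \eqref{ortho} and Lemma \ref{trace}, for almost every $s$,
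\begin{align*}
\frac d{ds}\log\omega&=-\sum_j\big(A\psi_j+\tB(\bar u,\psi_j),A\psi_j\big)=-T+\Big(\sum_jB(\psi_j,\psi_j),A\bar u\Big)\\
&\le-T+4T^{1/4}|A\bar u|\le-\frac T2+3\cdot2^{1/3}|A\bar u|^{4/3}.
\end{align*}
Now $T\ge n^2/16$, and $\int_0^1|A\bar u|^{4/3}\le(2G^2)^{2/3}$ by \eqref{apriori}. Thus
\begin{equation}\label{volume}
\alpha_1\cdots\alpha_n\le\exp\big(-n^2/32+6\sigma^2\big)\qquad\text{for all }n .
\end{equation}

Let $\eta=e^{-2\sigma-3}$, and let $n$ be the number of singular values greater than $\eta$. The image of the unit ball under $\Lambda(a,b)$ lies within distance $\eta$ of an $n$-dimensional ellipsoid $\mathcal E$ with semiaxes $\alpha_1,\dots,\alpha_n$. Choose a maximal $\eta$-separated subset of $\mathcal E$. The $n$-dimensional balls of radius $\eta/2$ about its points are disjoint and lie in $\frac32\mathcal E$. So it has at most $(3/\eta)^n\alpha_1\cdots\alpha_n$ points. By \eqref{volume}, the logarithm of this number is at most
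\[
n(2\sigma+3+\log3)-\frac{n^2}{32}+6\sigma^2\le8(2\sigma+4.1)^2+6\sigma^2\le304\sigma^2 .
\]
The balls of radius $2\eta$ about these points cover the image, and $2\eta e^\sigma\le e^{-\sigma}/10$.
\end{proof}

\subsection{An extended system}
On $Q=\cA\times\cA\times\{\zeta\in V:\|\zeta\|\le1\}$ define
\[
\Phi(a,b,\zeta)=\big(S(1)a,\ S(1)b,\ e^\sigma\Lambda(a,b)\zeta\big)\in V^3 .
\]
A \emph{backward orbit} is a sequence $(x_k)_{k\ge0}$ in $Q$ with $\Phi(x_{k+1})=x_k$ for all $k$. Let $Z$ be the set of first terms of backward orbits. Every term of a backward orbit lies in $Z$, so $Z\subset\Phi(Z)$.

The map $\Phi$ is continuous. The set $\Phi(Q)$ is precompact, because the operators $\Lambda(a,b)$ are compact and depend continuously on $(a,b)\in\cA\times\cA$. By a diagonal argument, any sequence of backward orbits has a subsequence that converges term by term to a backward orbit. In particular $Z$ is compact.

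\begin{proposition}\label{dimZ}
We have $\dim Z\le d$ in $V^3$.
\end{proposition}

\begin{proof}
Give $V^3$ the equivalent norm $\max\{\|a\|,\|b\|,\theta\|\zeta\|\}$, where $\theta=e^{-2\sigma}/(10C_*)$. Let $r\le e^{-\sigma}/(10C_*)$, and let $x,x_0\in Z$ be at distance at most $r$. By \eqref{secant} and \eqref{lipz},
\[
\Phi(x)-\Phi(x_0)=\big(\Lambda(a_0,a_0)(a-a_0),\ \Lambda(b_0,b_0)(b-b_0),\ e^\sigma\Lambda(a_0,b_0)(\zeta-\zeta_0)\big)+y,
\]
where the norm of $y$ is at most $\max\{C_*r^2,\theta e^\sigma C_*r\}\le e^{-\sigma}r/10$. Apply Lemma \ref{cover} to each of the three components. It shows that $\Phi$ maps the part of $Z$ within distance $r$ of $x_0$ into $\cN^3$ balls of radius $e^{-\sigma}r/5$.

Let $\mathcal M(r)$ be the least number of balls of radius $r$, centered in $Z$, that cover $Z$. Since $Z\subset\Phi(Z)$, and moving a center into $Z$ at most doubles the radius, we get $\mathcal M(e^{-\sigma}r)\le\cN^3\mathcal M(r)$. Iteration gives $\dim Z\le3\sigma^{-1}\log\cN\le912\sigma\le d$.
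\end{proof}

Since $\cA$ is invariant, $\cA\times\cA\times\{0\}\subset Z$. This proves Theorem \ref{thdim}. \qed

\section{Proof of Theorem \ref{thlift}}\label{pflift}

We modify the feedback equation of \cite{AOT,FJKT2} in two ways. The mismatch is fed back through the adjoint of $J$, as is usual for observers in control theory; with a suitable gain this lets us use Agmon's inequality as in \cite{JT}. We also use that a difference of two solutions can be estimated when only \emph{one} of them is of the size of the attractor, which allows a cutoff.

\subsection{The feedback equation}
Let $R:\bR^N\to H$ be the adjoint of $JA^{-1}$, so that $(R\xi,A\phi)=\xi\cdot J\phi$. Put
\[
\mu=4h^{-4},\qquad E(\phi)=|A\phi|^2+\mu|J\phi|^2 .
\]
By \eqref{adm}, $|\phi|\le\sqrt2h^2E(\phi)^{1/2}$. Together with $\|\phi\|^2\le|\phi||A\phi|$ and \eqref{agmon}, this gives
\begin{equation}\label{coercive}
\|\phi\|^2\le\sqrt2h^2E(\phi),\qquad\|\phi\|_\infty\le2^{1/4}c_AhE(\phi)^{1/2}.
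\end{equation}
For $v\in X$ consider
\begin{equation}\label{nudge}
\frac{dw}{ds}+Aw+B(w,w)=f-\mu R(Jw-v),\qquad s\in\bR .
\end{equation}
Taking the inner product with $Aw$ and using \eqref{ortho}, we find
\[
\frac d{ds}\|w\|^2+E(w)\le G^2+\mu\|v\|_X^2 .
\]
The $n$th Galerkin approximation, started from $0$ at time $-n$, obeys the same inequality. These approximations are therefore uniformly bounded in $V$ and, on unit time intervals, in $L^2(D(A))$. Their time derivatives are locally bounded in $L^2(H)$. The map $RJ:D(A)\to H$ is bounded and linear, so Aubin's theorem and a diagonal argument let us pass to the limit as for the NSE. Thus \eqref{nudge} has at least one solution $w\in Y$, for every $v\in X$. Any solution in $Y$ has $dw/ds\in L^2_{\rm loc}(\bR;H)$, which justifies the energy identities below.

\subsection{Bound for differences}

\begin{lemma}\label{difflemma}
Let $[A\psi]\le3G$ and let $\gamma$ be bounded. Suppose that on some interval $\|\delta\|^2$ is locally absolutely continuous and
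\begin{equation}\label{energy}
\frac12\frac d{ds}\|\delta\|^2+E(\delta)=(B(\delta,\delta),A\psi)+\mu\gamma\cdot J\delta .
\end{equation}
Then for $r\le s$ in this interval,
\begin{equation}\label{decay}
\|\delta(s)\|^2\le e^{1/(5h^2)}\Big(e^{-(s-r)/(2h^2)}\|\delta(r)\|^2+16h^{-2}\sup|\gamma|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{coercive} and Young's inequality,
\begin{gather*}
|(B(\delta,\delta),A\psi)|\le\|\delta\|_\infty\|\delta\||A\psi|\le\tfrac14E(\delta)+\sqrt2c_A^2h^2|A\psi|^2\|\delta\|^2,\\
\mu|\gamma\cdot J\delta|\le\tfrac14E(\delta)+\mu|\gamma|^2 .
\end{gather*}
Hence
\begin{equation}\label{diffineq}
\frac d{ds}\|\delta\|^2+E(\delta)\le3c_A^2h^2|A\psi|^2\|\delta\|^2+2\mu|\gamma|^2 .
\end{equation}
By the definition of $h$,
\[
\int_r^s3c_A^2h^2|A\psi|^2\le27c_A^2h^2G^2(s-r+1)=\frac{3}{16h^2}(s-r+1).
\]
Also $E(\delta)\ge\|\delta\|^2/(\sqrt2h^2)$, and $\frac1{\sqrt2}-\frac3{16}\ge\frac12$. Gronwall's inequality gives \eqref{decay}.
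\end{proof}

Let $w_1,w_2\in Y$ solve \eqref{nudge} with data $v_1,v_2\in X$, and assume only that $\|w_1\|_Y\le3G$. The difference $\delta=w_2-w_1$ satisfies
\[
\frac{d\delta}{ds}+A\delta+\tB(w_1,\delta)+B(\delta,\delta)=-\mu R(J\delta-\gamma),\qquad\gamma=v_2-v_1 .
\]
By \eqref{ortho}, identity \eqref{energy} holds with $\psi=w_1$. Letting $r\to-\infty$ in \eqref{decay} bounds $\sup_s\|\delta(s)\|$. Integrating \eqref{diffineq} over unit intervals then bounds $[A\delta]$. We obtain
\begin{equation}\label{onesided}
\|w_1-w_2\|_Y\le e^{cG}\|v_1-v_2\|_X .
\end{equation}
In particular, a solution with $\|w\|_Y\le3G$ is the only solution in $Y$ for its datum.

\subsection{The lifting map}
Let $\chi$ be the continuous function equal to $1$ on $[0,2G]$, equal to $0$ on $[3G,\infty)$, and affine in between. Define
\[
W(v)=\chi(\|w\|_Y)\,w,
\]
where $w\in Y$ is any solution of \eqref{nudge}. This is unambiguous: either the solution is unique, or $\chi$ vanishes on all of them. Clearly $\|W(v)\|_Y\le3G$. Each $u\in\cK$ solves \eqref{nudge} with $v=Ju$, so $W(Ju)=u$ by \eqref{apriori}.

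Finally, let $w_1,w_2$ correspond to $v_1,v_2$, and write $\chi_i=\chi(\|w_i\|_Y)$. If $\chi_1=\chi_2=0$, then $W(v_1)=W(v_2)$. Otherwise we may assume that $\|w_1\|_Y\le3G$, and then
\[
\|W(v_1)-W(v_2)\|_Y\le|\chi_1-\chi_2|\,\|w_1\|_Y+\chi_2\|w_1-w_2\|_Y\le4\|w_1-w_2\|_Y .
\]
Now \eqref{onesided} completes the proof. \qed

\section{Proof of Theorem \ref{thstab}}\label{pfstab}

\subsection{Reduction to a uniqueness property}
We write the terms of a backward orbit as $x_k=(a_k,b_k,\zeta_k)$.

\begin{lemma}\label{criterion}
Suppose that $J$ has the following property.
\begin{enumerate}
\item[(U)] If a backward orbit satisfies $Jz_{x_k}=0$ almost everywhere on $(0,1)$ for every $k\ge1$, then $\zeta_0=0$.
\end{enumerate}
Then \eqref{stab} holds for some $L$.
\end{lemma}

\begin{proof}
If not, there are $u_n,\tilde u_n\in\cK$ such that $\delta_n=u_n-\tilde u_n$ satisfies $\|\delta_n(0)\|>n|J\delta_n|_\sigma$. Since $\delta_n$ is bounded in $V$, the maximum
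\[
\rho_n=\max_{k=0,1,2,\dots}e^{-\sigma k}\|\delta_n(-k)\|\ \ge\ \|\delta_n(0)\|>0
\]
is attained at some $k_n$. By \eqref{secant}, the points
\[
x_k^n=\Big(u_n(-k_n-k),\ \tilde u_n(-k_n-k),\ \rho_n^{-1}e^{-\sigma(k_n+k)}\delta_n(-k_n-k)\Big),\qquad k\ge0,
\]
form a backward orbit, with $\|\zeta_0^n\|=1$. For $k\ge1$ and $0\le s\le1$,
\[
|Jz_{x_k^n}(s)|=\rho_n^{-1}e^{-\sigma(k_n+k)}|J\delta_n(s-k_n-k)|\le\rho_n^{-1}|J\delta_n|_\sigma<1/n .
\]
A subsequence of these orbits converges term by term to a backward orbit $(x_k)$ with $\|\zeta_0\|=1$. By \eqref{lipz}, $z_{x_k^n}\to z_{x_k}$ in $L^2(0,1;D(A))$ along it. So $Jz_{x_k}=0$ almost everywhere for all $k\ge1$, contradicting (U).
\end{proof}

\subsection{Linear combinations}
We verify (U) for almost every operator in family (I). The counting argument is that of \cite{SYC}. For rational $r\in[0,1]$ let
\[
\Sigma_r=\Big\{\int_0^rJ_0z_x(s)\,ds:\ x\in Z\Big\}\subset\bR^{N_0}.
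\]
By \eqref{lipz} this is a Lipschitz image of $Z$, so $\dim\Sigma_r\le d$ by Proposition \ref{dimZ}.

Fix $d'\in(d,N)$ and an integer $p\ge1$. Cover $\Sigma_r\cap\{|y|\ge1/p\}$ by $O(\varepsilon^{-d'})$ balls of radius $\varepsilon$, with centers $y_i$ in this set. If a matrix $M$ of norm at most $p$ annihilates a point of the set, then $|My_i|\le p\varepsilon$ for some $i$. In that case each of the $N$ rows of $M$ has a component of size at most $p^2\varepsilon$ in the direction of $y_i$. Such matrices thus form a set of outer measure $O(\varepsilon^{N-d'})$, which tends to $0$ with $\varepsilon$. Taking the union over $p$ and $r$, we see that almost every $M$ satisfies
\begin{equation}\label{goodM}
My\ne0\qquad\text{for all }y\in\textstyle\bigcup_r\Sigma_r\setminus\{0\}.
\end{equation}

Take such an $M$, and a backward orbit as in (U) for $J=MJ_0$. By \eqref{goodM}, $\int_0^rJ_0z_{x_k}=0$ for every rational $r$. So $J_0z_{x_k}=0$ almost everywhere, for each $k\ge1$. Define
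\[
z(s)=e^{\sigma k}z_{x_k}(s+k)\qquad\text{for }-k\le s\le-k+1,\quad k\ge1 .
\]
These pieces fit together to give a solution of the equation in \eqref{lin} on $(-\infty,0]$, where $\bar u$ is the mean of two elements of $\cK$. Moreover $z(0)=\zeta_0$, $\|z(-k)\|\le e^{\sigma k}$, and $J_0z=0$ almost everywhere. Hence $z$ satisfies \eqref{energy} for the admissible operator $J_0$, with $\psi=\bar u$ and $\gamma=0$. By \eqref{decay},
\[
\|\zeta_0\|^2\le C\exp\Big(2\sigma k-\frac k{2h^2}\Big)\qquad\text{for all }k\ge1.
\]
Since $1/(2h^2)=6c_AG>2\sigma$, we conclude that $\zeta_0=0$. This is (U).

\subsection{Nodal values}
Now let $f$ be real analytic. By the Gevrey regularity theorem of Foias and Temam \cite{FT}, $\cA$ is bounded in $D(e^{2\tau A^{1/2}})$ for some $\tau>0$. So the Fourier coefficients of $a\in\cA$ satisfy $\sum_j|j|e^{\tau|j|}|\hat a_j|\le C$.

Let $\Gamma=e^{\tau sA^{1/2}}$ for $0\le s\le1$. From $e^{\tau s|j+l|}\le e^{\tau s|j|}e^{\tau s|l|}$ and Young's convolution inequality we get $|\Gamma\tB(\bar u,z)|\le C\|\Gamma z\|$. The Galerkin approximations of \eqref{lin} therefore satisfy
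\[
\frac12\frac d{ds}\|\Gamma z\|^2+|A\Gamma z|^2\le(\tau+C)\|\Gamma z\|\,|A\Gamma z| .
\]
Integrating and passing to the limit gives
\begin{equation}\label{gevrey}
\|e^{\tau sA^{1/2}}z_x(s)\|\le C\qquad\text{for }x\in Q,\quad0\le s\le1 .
\end{equation}
Let $Z_3$ be the set of third components of points of $Z$. Since $Z\subset\Phi(Z)$, it consists of real analytic fields and is bounded in every Sobolev space. By interpolation, for every $m$ and every $\vartheta\in(0,1)$,
\[
\|\zeta-\zeta_*\|_{C^m}\le C\|\zeta-\zeta_*\|^\vartheta\qquad\text{for }\zeta,\zeta_*\in Z_3 .
\]
By Proposition \ref{dimZ}, it follows that $\dim Z_3\le d$ in every $C^m$.

We claim that, for almost every $(\xi_1,\dots,\xi_n)$, no nonzero $\zeta\in Z_3$ vanishes at all the nodes. We adapt the argument of Friz and Robinson \cite{FR}. A nonzero analytic field vanishes to finite order at each of its zeros. So if $\zeta(\xi_i)=0$, some partial derivative $D_i\zeta$ of one component, possibly of order zero, vanishes at $\xi_i$ and has nonzero gradient there. There are countably many choices of the operators $D_i$. It therefore suffices to fix $D_1,\dots,D_n$ and an integer $p\ge1$, and to show that the set
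\[
\mathcal Z=\big\{(\xi_i)\in\Omega^n:\ \exists\,\zeta\in Z_3\text{ with }D_i\zeta(\xi_i)=0,\ |\nabla D_i\zeta(\xi_i)|\ge1/p\text{ for all }i\big\}
\]
is null.

Take $m$ greater than the order of every $D_i$, and $d'\in(d,n)$. Cover $Z_3$ by $O(\varepsilon^{-d'})$ balls of radius $\varepsilon$ in $C^m$, centered in $Z_3$. For small $\varepsilon$, each point of $\mathcal Z$ satisfies, for one of the centers $\zeta_*$ and for all $i$,
\begin{equation}\label{strip}
|D_i\zeta_*(\xi_i)|\le\varepsilon,\qquad|\nabla D_i\zeta_*(\xi_i)|\ge\frac1{2p}.
\end{equation}
The functions $D_i\zeta_*$ are uniformly bounded in $C^2$. So we can divide $\Omega$ into finitely many squares, independently of $\varepsilon$ and $\zeta_*$, with the following property. On any square containing a point $\xi_i$ that satisfies \eqref{strip}, one of the two first derivatives of $D_i\zeta_*$ has modulus at least $1/(8p)$ throughout. By Fubini's theorem, the points $\xi_i$ satisfying \eqref{strip} then form a set of area at most $C\varepsilon$. Thus $\mathcal Z$ has outer measure $O(\varepsilon^{n-d'})$, and the claim follows.

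Choose nodes as in the claim, and take a backward orbit as in (U). By \eqref{gevrey} and interpolation, $z_{x_1}$ is continuous from $[\frac12,1]$ to $D(A)$. Hence $J\zeta_0=e^\sigma Jz_{x_1}(1)=0$. Since $\zeta_0\in Z_3$, it is zero. So (U) holds for almost every operator in family (II) as well, and Lemma \ref{criterion} completes the proof of Theorem \ref{thstab}. \qed

\begin{thebibliography}{99}

\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, Continuous data assimilation using general interpolant observables, \emph{J. Nonlinear Sci.} 24 (2014), 277--304.

\bibitem{BFMT} A. Biswas, C. Foias, C. F. Mondaini and E. S. Titi, Downscaling data assimilation algorithm with applications to statistical solutions of the Navier-Stokes equations, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019); arXiv:1711.04067.

\bibitem{CF} P. Constantin and C. Foias, \emph{Navier-Stokes Equations}, University of Chicago Press, 1988.

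\bibitem{CFT} P. Constantin, C. Foias and R. Temam, On the dimension of the attractors in two-dimensional turbulence, \emph{Physica D} 30 (1988), 284--296.

\bibitem{DO} A. Douady and J. Oesterl\'e, Dimension de Hausdorff des attracteurs, \emph{C. R. Acad. Sci. Paris S\'er. A} 290 (1980), 1135--1138.

\bibitem{EKZ} A. Eden, V. Kalantarov and S. Zelik, Counterexamples to the regularity of Ma\~n\'e projections and global attractors, arXiv:1108.0217.

\bibitem{FJKT1} C. Foias, M. S. Jolly, R. Kravchenko and E. S. Titi, A determining form for the 2D Navier-Stokes equations -- the Fourier modes case, \emph{J. Math. Phys.} 53 (2012); arXiv:1208.5134.

\bibitem{FJKT2} C. Foias, M. S. Jolly, R. Kravchenko and E. S. Titi, A unified approach to determining forms for the 2D Navier-Stokes equations -- the general interpolants case, \emph{Russian Math. Surveys} 69 (2014); arXiv:1309.0247.

\bibitem{FJLT} C. Foias, M. S. Jolly, D. Lithio and E. S. Titi, One-dimensional parametric determining form for the two-dimensional Navier-Stokes equations, \emph{J. Nonlinear Sci.} 27 (2017); arXiv:1604.01727.

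\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier-Stokes equations, \emph{J. Funct. Anal.} 87 (1989), 359--369.

\bibitem{FR} P. K. Friz and J. C. Robinson, Parametrising the attractor of the two-dimensional Navier-Stokes equations with a finite number of nodal values, \emph{Physica D} 148 (2001), 201--220.

\bibitem{HK} B. R. Hunt and V. Yu. Kaloshin, Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces, \emph{Nonlinearity} 12 (1999), 1263--1275.

\bibitem{IZ} A. Ilyin and S. Zelik, Attractors for the Navier-Stokes-Voight equations and their dimension, arXiv:2503.20760.

\bibitem{JT} D. A. Jones and E. S. Titi, Upper bounds on the number of determining modes, nodes, and volume elements for the Navier-Stokes equations, \emph{Indiana Univ. Math. J.} 42 (1993), 875--887.

\bibitem{KKZ} V. Kalantarov, A. Kostianko and S. Zelik, Determining functionals and finite-dimensional reduction for dissipative PDEs revisited, arXiv:2111.04125.

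\bibitem{KISZ} A. Kostianko, A. Ilyin, D. Stone and S. Zelik, Multi-vortices and lower bounds on the attractor dimensions for 2D Navier-Stokes equations, arXiv:2507.04645.

\bibitem{Liu} V. X. Liu, A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier-Stokes equations, \emph{Comm. Math. Phys.} 158 (1993), 327--339.

\bibitem{McS} E. J. McShane, Extension of range of functions, \emph{Bull. Amer. Math. Soc.} 40 (1934), 837--842.

\bibitem{SYC} T. Sauer, J. A. Yorke and M. Casdagli, Embedology, \emph{J. Stat. Phys.} 65 (1991), 579--616.

\bibitem{T} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

\end{thebibliography}

\end{document}
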